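\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Analytic Self-Similar Collapse of a Complex Scalar Field, with Application to Naked Singularities in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every sufficiently large dimension the Einstein equations coupled to a complex massless scalar field have real analytic self-similar solutions of Hirschmann--Eardley type. Their number tends to infinity with the dimension. They have a regular centre, are analytic across the past light cone of the singularity, and extend to its future light cone without trapped spheres. As an application we obtain locally naked singularities from smooth, asymptotically flat data. The proof is a shooting argument in the complex domain and is not computer assisted.
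\end{abstract}

\section{Introduction}

In this paper we construct smooth solutions of the Einstein--scalar field equations which collapse self-similarly to a point. The difficulty lies at the past light cone of the singularity, where a solution with a regular centre is in general only finitely differentiable.

The naked singularities of Christodoulou \cite{C94} have this defect, and his instability theorem \cite{C99} is also set in low regularity. Recent stability results for his solutions are in \cite{Z}. Smooth solutions were found numerically: by Choptuik \cite{Ch} for a real field, with discrete self-similarity, and by Hirschmann and Eardley \cite{HE} for a complex field, with a continuous self-similarity that rotates the phase. Reiterer and Trubowitz \cite{RT} gave a computer assisted proof that Choptuik's solution exists in four dimensions, on a neighbourhood of the solid past cone. For fluids, smooth examples are due to Guo, Had\v{z}i\'c and Jang \cite{GHJ}.

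In dimensions $D>4$, smooth self-similar scalar collapse has been studied numerically \cite{SO,EEG2} and by formal expansions in $1/D$ \cite{EH,EEG1}. Leaving aside homogeneous cosmologies, whose singularity is spacelike, we know of no existence theorem there. Nor do we know of a proof, in any dimension, that a smooth solution of Hirschmann--Eardley type exists. We establish existence for all large $D$, up to the future light cone. Our method does not reach $D=4$, and we do not claim that our solutions lie at the threshold of black hole formation.

For large $D$ and large frequency $\omega$, the obstruction to smoothness is a wave reflected at a complex turning point. Gravity produces a second wave at a cubic resonance. Relative to the first, its size is a constant times $|\phi|^2\sqrt\omega\,(3/4)^{i\omega}$. The two can therefore cancel at small amplitude.

The large $D$ limit that we use is a version of the one in \cite{EH}. Selection of profiles by a vanishing Stokes constant is familiar from exponential asymptotics \cite{KS,CTW}. We combine this idea with Poincar\'e--Dulac normal forms \cite{A} and with cone conditions checked on the vector field. Conditions of the latter kind are used in \cite{CW} to enclose strong invariant manifolds. We need only elementary versions, which are proved below.

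Section \ref{s:pre} collects preliminaries and Section \ref{s:main} states the results. In Section \ref{s:coord} we complexify the equations and give normal forms. Section \ref{s:con} constructs two families of solutions, which are matched in Section \ref{s:proof}. Closing remarks and an appendix follow.

\section{Preliminaries}\label{s:pre}

\subsection{Notations}

We write $D=n+2$ and
\[
\eps=1/n,\qquad h=1/\omega,\qquad\lambda=2\omega,\qquad W_c=(2\eps)^{-1/2}.
\]
From Section \ref{s:coord} on, $\omega$ is large and $0<\eps\le\omega^{-100}$. The symbols $O$ and $o$ refer to $\omega\to\infty$, uniformly in $\eps$ and in the other parameters within their stated ranges. A constant denoted $C_1$ is arbitrary but fixed.

\subsection{Two classical tools}

\begin{theorem}[Briot--Bouquet, {\cite[Chapter 4]{IKSY}}]\label{t:BB}
Let $F$ be holomorphic with $F(0,z_0)=0$. If no eigenvalue of $D_zF(0,z_0)$ is a positive integer, then $y\,z_y=F(y,z)$ has a unique holomorphic solution with $z(0)=z_0$. It depends holomorphically on parameters.
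\end{theorem}

\begin{lemma}[Averaging]\label{l:av}
On a fixed compact interval let $z'=\sum a_\nu(x)P_\nu(z)+o(1)$, with finitely many fixed polynomials $P_\nu$ and an error that is uniform for bounded $z$. If the $a_\nu$ are uniformly bounded and have primitives that are uniformly $o(1)$, then solutions with bounded initial values vary by $o(1)$.
\end{lemma}

\begin{proof}
While $z$ stays within distance one of its initial value, $z'$ is bounded. Integration by parts then gives $\int a_\nu P_\nu(z)=o(1)$.
\end{proof}

\subsection{The self-similar Einstein equations}

For a metric $\mathbf g$ and a complex function $\phi$ the equations are
\begin{equation}\label{e:E}
\operatorname{Ric}(\mathbf g)=\re(d\phi\otimes d\bar\phi),\qquad\Box_{\mathbf g}\phi=0.
\end{equation}
With $d\Omega_n^2$ the metric of the unit $n$-sphere, we take
\begin{equation}\label{e:ans}
\mathbf g=b(\xi)\Big[dr^2-\frac\eps2\big(r\,d\xi+2W(\xi)\,dr\big)^2\Big]+r^2d\Omega_n^2,\qquad\phi=r^{i\omega}f(\xi).
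\end{equation}
Put
\[
q=f',\qquad g=\tfrac{i\omega}2f-Wq,\qquad Q=|q|^2+2\eps|g|^2+4\eps W\re(q\bar g).
\]

\begin{lemma}\label{l:red}
Suppose that
\begin{equation}\label{e:ode}
(q+2\eps Wg)'=(1+i\eps\omega)g,\qquad W'=\tfrac12-Q,
\end{equation}
and that $b:=1+2Q/(n-1)$ is positive. Then \eqref{e:ans} solves \eqref{e:E}.
\end{lemma}

\begin{proof}
See Appendix \ref{a:red}.
\end{proof}

The coefficient of $q'$ in \eqref{e:ode} is $1-2\eps W^2$, so the system is singular at $W=\pm W_c$. These are the two light cones. The centre is at $W=+\infty$, where we use
\begin{equation}\label{e:yNm}
y=\frac{\omega^2}{4W^2},\qquad N=|f|^2,\qquad m=-\frac g{yf}.
\end{equation}
Both cones have $y=y_c:=\eps\omega^2/2$.

\section{Statement of main results}\label{s:main}

\begin{theorem}\label{t:ode}
There are constants $\omega_0,j_0,C$ with the following property. Let
\[
\omega_j=\omega_0+\frac{2\pi j}{\log(4/3)},\qquad j\ge j_0,\qquad n\ge(2\omega_j)^{100}.
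\]
Then for some $\omega$ with $|\omega-\omega_j|\le1$, system \eqref{e:ode} has a real analytic solution on an interval $(\xi_-,\infty)$, with $\xi_-$ finite, such that:
\begin{enumerate}
\item $W$ increases from $-W_c$ to $+\infty$;
\item $|Q|\le1/10$, $|f|\le C\omega^{-1/4}$, and $q$ is bounded near $\xi_-$;
\item as $\xi\to\infty$, the functions $N$ and $m$ extend analytically in $y$ to $y=0$, and $N(0)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:st}
For every sufficiently large $D$ there is a real analytic, spherically symmetric solution $(\mathcal M,\mathbf g,\phi)$ of \eqref{e:E} in dimension $D$ such that:
\begin{enumerate}
\item a group of dilations acts by $\mathbf g\mapsto a^2\mathbf g$, $\phi\mapsto a^{i\omega}\phi$, with $\omega>0$;
\item the centre is regular, with proper time $t\in(-\infty,0)$, and the scalar curvature along it is a negative constant times $t^{-2}$;
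\item the past light cone of the singularity lies in the interior of $\mathcal M$;
\item no symmetry sphere is trapped or marginally trapped;
\item $\mathcal M$ is bounded to the future by an outgoing null cone issuing from the singularity, up to which $\mathbf g$ and $\phi$ are locally Lipschitz for $r>0$.
\end{enumerate}
There are at least $cD^{1/100}$ such solutions with distinct $\omega$, where $c>0$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{t:af}
For every sufficiently large $D$ there are smooth initial data for \eqref{e:E} on $\mathbb R^{D-1}$, equal to Schwarzschild--Tangherlini data outside a compact set, which form a locally naked singularity. More precisely, their development contains a region of $\mathcal M$ which includes the final segment of the centre and is bounded in part by an initial piece of the outgoing cone.
\end{theorem}

The proofs are in Section \ref{s:proof}.

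\section{Complex coordinates and normal forms}\label{s:coord}

We complexify \eqref{e:ode} by replacing $\bar f$ with an independent unknown $\tilde f$. Every formula then has a companion, obtained by exchanging tilded and untilded quantities and replacing $i$ with $-i$. A state is \emph{real} if $W$ is real and the tilded quantities are the conjugates of the others. The system is invariant under the \emph{scaling} $(f,\tilde f)\mapsto(af,\tilde f/a)$, and under the reflection $(\xi,W,q,\tilde q)\mapsto-(\xi,W,q,\tilde q)$. The variables $(y,N,m,\tilde m)$, with $N=f\tilde f$, describe states modulo these symmetries.

\subsection{Coordinates for large $W$}

Let $\ell=1-2ihym$. Then
\[
Wq=\tfrac{i\omega}2\ell f,\qquad W\partial_\xi=-y(1-2Q)\partial_y,\qquad q+2\eps Wg=\frac fW\Big(\frac{i\omega}2+(y-y_c)m\Big).
\]
Hence \eqref{e:ode} becomes
\begin{align}
(1-2Q)N_y&=-(m+\tilde m)N,\label{e:N}\\
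4h^2y(1-2Q)\big((y-y_c)m\big)_y&=(1+i\eps\omega)m\notag\\
&\quad-\big(1-2ih(y-y_c)m\big)\big(\ell+ih(1-2Q)\big),\label{e:m}
\end{align}
together with the companion of \eqref{e:m}, where
\[
Q=yN\big(\ell\tilde\ell+2\eps ym\tilde m-i\eps\omega(\ell\tilde m-\tilde\ell m)\big).
\]

For $|y|\ge1$ we use $u=hy$ and the time $\tau$ defined by $d\xi=-(W/y)\,d\tau$, so that $dy/d\tau=1-2Q$. A dot stands for $d/d\tau$. Set
\begin{gather*}
\ell_0(u)=\frac2{1+\sqrt{1+8iu}},\qquad\Theta_0(u)=\ell_0(u)^2+\ell_0(-u)^2,\\
\Lambda=\operatorname{diag}(\Lambda_1,\Lambda_2),\qquad\Lambda_{1,2}(u)=\frac{\sqrt{1\pm8iu}}{4u^2}.
\end{gather*}

\begin{lemma}\label{l:far}
There is $u_0>0$ such that for $|u|<u_0$, $|N|\le h^{1/3}$ and $|m|,|\tilde m|\le2$ there are holomorphic coordinates $(\sigma,p,\mathbf d)\in\mathbb C\times\mathbb C\times\mathbb C^2$ with the following properties. The functions $\sigma,p$ depend only on $(u,N,h)$, and
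\begin{gather*}
\sigma=u+O\big(|N|(|u|+h)\big),\qquad p=N(1+O(N)),\\
\big(m-\ell_0(u)^2,\ \tilde m-\ell_0(-u)^2\big)=\mathbf d+O(|N|+h).
\end{gather*}
For $|u|\ge h$,
\begin{align}
\dot\sigma&=h+O(h^{20}+|\mathbf d|),\qquad\dot p=\big(-\Theta(\sigma)+O(h^{20}+|\mathbf d|)\big)p,\label{e:slow}\\
\dot{\mathbf d}&=\big(\Lambda(u)+O(h/|u|+|N|^2)\big)\mathbf d+O\big((h^{20}+|\mathbf d|^2)/|u|^2\big),\label{e:fast}
\end{align}
where $\Theta=\Theta_0+O(h)$ is holomorphic.
\end{lemma}

\begin{proof}
See Appendix \ref{a:far}.
\end{proof}

\subsection{Coordinates for $W=O(\sqrt\omega)$}

Put
\begin{gather*}
\xi=2e^{-i\pi/4}\sqrt\lambda\,x,\qquad W=e^{-i\pi/4}\sqrt\lambda\,Y,\\
v=\Big(f,\frac{f_x}{i\lambda}\Big),\qquad\tilde v=\Big(\tilde f,\frac{\tilde f_x}{i\lambda}\Big),\qquad\Pi=v\otimes\tilde v.
\end{gather*}
Positive $\xi$ corresponds to $\arg x=\pi/4$, and
\begin{equation}\label{e:link}
u=\frac i{8Y^2},\qquad\frac{dx}{d\tau}=4ihY^3,\qquad\frac{v_2}{v_1}=\frac\ell{2Y},\qquad\frac{\tilde v_2}{\tilde v_1}=-\frac{\tilde\ell}{2Y}.
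\end{equation}
For bounded $Y$ and $\Pi$ the system reads
\begin{equation}\label{e:v}
v_x=i\lambda A(Y)v,\qquad\tilde v_x=i\lambda\tilde A(Y)\tilde v,\qquad Y_x=1+\tfrac{i\lambda}2v_2\tilde v_2,
\end{equation}
\[
A(Y)=\begin{pmatrix}0&1\\-1&2Y\end{pmatrix},\qquad\tilde A(Y)=\begin{pmatrix}0&1\\1&2Y\end{pmatrix}.
\]
Here we have omitted the terms containing $\eps$. They are $O(h^{90})$ times $|v|$, $|\tilde v|$ and $|\Pi|$, respectively, and are absorbed in the errors below.

The eigenvalues of $A(x)$ and $\tilde A(x)$ are
\[
k_\pm=x\pm\rho,\qquad\tilde k_\pm=x\pm\tilde\rho,\qquad\rho=\sqrt{x^2-1},\quad\tilde\rho=\sqrt{x^2+1},
\]
where $x,\rho,\tilde\rho$ lie in the closed first quadrant. Let $x_*=5/\sqrt{24}$.

\begin{lemma}\label{l:nf}
Let $x_0\ge1$. For $Y$ in a disc about $x_0$ and $|\Pi|\le h^{1/4}$ there are coordinates
\[
I=Y+P,\qquad V=(\mathrm{Id}+G)v,\qquad\tilde V=(\mathrm{Id}+\tilde G)\tilde v.
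\]
Here $P,G,\tilde G$ are polynomials in $(\Pi,h)$, holomorphic in $Y$ and zero at $\Pi=0$, and $P$ does not depend on $x_0$. In these coordinates
\[
I_x=1+O(h^9),\qquad V_x=i\lambda\big(A(I)V+R\big)+O(h^9|V|),
\]
and likewise for $\tilde V$. The polynomials $R$ and $\tilde R$ have terms of bidegrees $(j+1,j)$ and $(j,j+1)$ in $(V,\tilde V)$, with $j\ge1$ and coefficients depending on $(I,h)$. Moreover:
\begin{enumerate}
\item If $x_0=1$, then $R=\tilde R=0$.
\item If $x_0\ne x_*$, there are no terms with $j=1$.
\item If $x_0=x_*$, the only term with $j=1$, in eigencoordinates, is a multiple of $V_-^2\tilde V_-$ in the equation for $V_+$. Its coefficient is nonzero at $I=x_*$, $h=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{a:nf}.
\end{proof}

We also need the linear system, which is \eqref{e:v} with $Y=x$. Let
\[
S_\pm=\frac{x^2}2\pm\int_1^x\rho,\qquad\tilde S_\pm=\frac{x^2}2\pm\int_0^x\tilde\rho,\qquad H=\im(S_-+\tilde S_-).
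\]
On the real axis $H=\int_x^1\sqrt{1-s^2}\,ds$ for $0\le x\le1$, and $H=0$ for $x\ge1$. Also $H(is)=H(s)$ for $s\ge0$. Since $k_-+\tilde k_-=O(x^{-3})$, the harmonic function $H$ is bounded. Hence
\begin{equation}\label{e:H}
H>0\quad\text{in the open first quadrant.}
\end{equation}
For $x>1$ choose eigenvectors $E_\pm(x)$ of $A(x)$ with $E_\pm'$ parallel to $E_\mp$. Choose $\tilde E_\pm$ for $x\ge0$ in the same way, with $\tilde E_\pm(0)=(1,\pm1)$.

The matrix $A$ has a simple turning point at $x=1$, and $\tilde A$ has no real turning point. The Liouville--Green approximation and the Airy connection formula give the following.

\begin{lemma}[{\cite[Chapters VII and VIII]{W}}]\label{l:lin}
On a fixed compact interval of $[0,\infty)$, the linear propagator from $x'$ to $x\ge x'$ is $O(\lambda^{1/3}e^{\lambda(H(x')-H(x))})$ for $v$, and $O(1)$ for $\tilde v$. For $|c|\le1$, the linear solutions with
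\[
v(0)=e^{-\pi\lambda/4}\big((1,-i)+c(1,i)\big),\qquad\tilde v(0)=(1,-1)+\bar c(1,1)
\]
satisfy $v=O(\lambda^{1/6}e^{-\lambda H})$ and, locally uniformly for $x>1$,
\begin{align*}
v&=C_-e^{i\lambda S_-}E_-+C_+e^{i\lambda S_+}E_++o(1),\\
\tilde v&=e^{i\lambda\tilde S_-}\tilde E_-+\bar c\,e^{i\lambda\tilde S_+}\tilde E_++o(1).
\end{align*}
The constants $C_\pm$ are nonzero and independent of $\lambda$ and $c$.
\end{lemma}

We shall match solutions on the section $\{I=X\}$, where $X$ is a large constant fixed in Lemma \ref{l:cont}. On it we write
\[
v=\sum b_\pm e^{i\lambda S_\pm(X)}E_\pm(X),\qquad\tilde v=\sum\tilde b_\pm e^{i\lambda\tilde S_\pm(X)}\tilde E_\pm(X).
\]
When $b_-\tilde b_-\ne0$, the triple
\[
J=\big(\lambda^{1/2}b_-\tilde b_-,\ b_+/b_-,\ \tilde b_+/\tilde b_-\big)
\]
determines the state up to scaling.

\section{Construction of two families of solutions}\label{s:con}

\subsection{Solutions with a regular centre}

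By Theorem \ref{t:BB}, system \eqref{e:N}--\eqref{e:m} has a unique holomorphic solution $\mathcal U_\alpha$ with
\[
N(0)=\alpha,\qquad m(0)=\frac{1+ih}{1+\eps},\qquad\tilde m(0)=\frac{1-ih}{1+\eps}.
\]
The eigenvalues in that theorem are $0$ and $-(n+1)/2$, the latter twice. We allow complex $\alpha$ with $|\alpha|\le C_1h^{1/2}$.

The variable $\zeta=-y_c^{-1}\log(1-y_c/y)$ maps the upper half plane onto the strip $-\pi/y_c<\im\zeta<0$. The centre is at $\re\zeta=-\infty$, and the cone is at $\re\zeta=+\infty$. For $|y|\ge1$ we have $\zeta=1/y+O(y_c)$. Let
\[
\mathcal D=\{-\pi/y_c\le\im\zeta\le0,\quad|\re\zeta|+|\im\zeta|\ge1/20\}.
\]

\begin{lemma}\label{l:in}
The solution $\mathcal U_\alpha$ extends holomorphically to $\mathcal D$, where
\begin{equation}\label{e:cone}
|m-1|,\ |\tilde m-1|\le h^{1/4},\qquad N=\alpha e^{-2y}(1+o(1)).
\end{equation}
If this extension is real at $y=15$, meaning $N\in\mathbb R$ and $\tilde m=\bar m$, then $\alpha$ is real and $\mathcal U_\alpha$ is holomorphic at $y=y_c$.
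\end{lemma}

\begin{proof}
On $\mathcal D$ the function $y$ is bounded, and
\[
|dy/d\zeta|=\frac{y_c^2}{4|\sinh(y_c\zeta/2)|^2}\le C|\zeta|^{-2}.
\]
Every point of $\mathcal D$ is reached from $\re\zeta=-\infty$, within $\mathcal D$, by a horizontal half line followed by at most one segment of slope one. These paths have bounded length in $y$.

While the first two inequalities in \eqref{e:cone} hold, \eqref{e:N} gives the formula for $N$, and $Q=O(h^{1/2})$. Then \eqref{e:m} reads
\[
4h^2m_\zeta=-(m-1)+O(h^{1/2}).
\]
Along our paths $|m-1|$ therefore decreases whenever it equals $h^{1/4}$, and the same holds for $\tilde m$. This cone condition preserves \eqref{e:cone}. Continuing over the simply connected sets $\mathcal D\cap\{\re\zeta\le a\}$, with $a$ increasing, gives the extension.

Since $N_y$ is bounded, $N$ has a limit $N_c(\alpha)$ as $y\to y_c$ in the closed upper half plane. This limit is holomorphic in $\alpha$ and equals $\alpha(1+o(1))$, also on a disc of twice the radius. By Cauchy's estimate $N_c$ is injective for $|\alpha|\le C_1h^{1/2}$. For real $\alpha$, uniqueness shows that $\mathcal U_\alpha$ is real on $(0,y_c)$. Thus $N_c(\bar\alpha)=\overline{N_c(\alpha)}$.

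If $\mathcal U_\alpha$ is real at $y=15$, then it is real on $(y_c,15]$. Hence $N_c(\alpha)$ is real, and so is $\alpha$. The solution is now real on both sides of $y_c$. Schwarz reflection, with $m$ and $\tilde m$ exchanged, extends it to a punctured disc about $y_c$. It is bounded there, so the singularity is removable.
\end{proof}

We next continue $\mathcal U_\alpha$ up to $|y|$ of order $\omega$. Let $\varrho(\tau)=\re(1/\tau)-\im(1/\tau)$ and
\[
\Omega=\{-\pi/8\le\arg\tau\le\pi/2,\quad6hX^2\le\varrho(\tau)\le0.09\}.
\]

\begin{lemma}\label{l:cont}
There is $X>2$, independent of $C_1$, such that for a suitable origin of $\tau$ the solution $\mathcal U_\alpha$ continues to $\Omega$, with
\[
|\mathbf d|\le h^{15},\qquad\sigma=h\tau+O(h^{14}),\qquad N=\alpha(1+o(1))\exp\Big(-\int_0^\tau\Theta(hs)\,ds\Big).
\]
In particular $y=\tau(1+o(1))$ and $|N|\le Ch^{1/2}e^{-\re\tau}$. Near $y=15$ this continuation agrees with that of Lemma \ref{l:in}.
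\end{lemma}

\begin{proof}
\emph{Starting values.} Reach the disc $|y+2-6i|\le1$ along horizontal lines in $\zeta$ from $\re\zeta=-1/2$. On them $\mathbf d=O(h^{1/4})$, and \eqref{e:fast} contracts at a rate of order $h^{-2}$. So $\mathbf d=O(h^{20})$ on the disc. At its centre set $\tau=\sigma/h$, and define $\alpha_0=\alpha(1+o(1))$ by requiring that $p$ equal
\[
p_0(\tau)=\alpha_0\exp\Big(-\int_0^\tau\Theta(hs)\,ds\Big)
\]
there. Near zero, $\Theta_0$ is close to $2$, and it is real on the imaginary axis. Integrating first vertically and then horizontally, we get $|p_0|\le Ch^{1/2}e^{-\re\tau}$ when $|h\tau|\le X^{-2}$ and $\re\tau$ is bounded below. Let $U(\tau)$ be the value of $u$ at $(\sigma,p)=(h\tau,p_0(\tau))$. For $|\tau|\ge1$ we have $U=h\tau(1+O(p_0))$.

\emph{A curve along which $\mathbf d$ is damped.} Write $\Lambda_j(u)=1/(4u^2)+r_j(u)$. Each $r_j$ has a simple pole at zero and is real on the imaginary axis. Put $s_1=1/(4hX^2)$ and consider the rectangle
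\[
-4\le\re\tau\le h^{-1/2},\qquad4\le\im\tau\le s_1+2.
\]
On it take the primitives $F_0$ of $1/(4U^2)-1/(4h^2\tau^2)$ and $F_j$ of $r_j(U)-r_j(h\tau)$ that vanish at a right corner. The integrands are exponentially small on the right side. Horizontal integration gives, with $s=\im\tau$,
\[
F_0=O\big(h^{1/2}(hs)^{-2}\big),\qquad F_j=O\big(h^{1/2}(hs)^{-1}\big).
\]
For $-4\le\re\tau\le0$ define $\tau^*$ by $1/\tau^*=1/\tau-4h^2F_0$. Then $\tau^*=\tau+O(h^{1/2})$ and
\[
\frac{d\tau}{4U^2}=\frac{d\tau^*}{4h^2\tau^{*2}}.
\]
Let $\Gamma$ be the curve $\tau^*=-2+is$, $6\le s\le s_1$. By Cauchy's estimate it is $O(h^{1/2})$-close in $C^1$ to a vertical segment. Along it
\[
\re\Big(\Lambda_j(U)\frac{d\tau}{ds}\Big)=-\frac s{h^2(4+s^2)^2}+\re\big(ir_j(h\tau^*)\big)+\frac{dD_j}{ds},
\]
where $D_j=\re\big(F_j(\tau)+\int_{\tau^*}^\tau r_j(hz)\,dz\big)$.

The first term on the right is at most $-1/(2h^2s^3)$. The second is $O(1/(hs^2))$, because $r_j(ihs)$ is real. The coefficient $O(h/|u|)$ in \eqref{e:fast} is $O(1/s)$. Since $hs\le1/(4X^2)$, both are small fractions of the first term if $X$ is large.

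Both $D_j$ and $dD_j/ds$ are $O(h^{-1/2}/s)$. For $s\le h^{-2/3}$ the derivative is negligible against the first term. For $s\ge h^{-2/3}$ we have $D_j=o(1)$, and we remove it by multiplying the $j$-th component of $\mathbf d$ by $e^{-D_j}$. Hence the forward propagator of $\Lambda(U)+O(h/|U|)$ along $\Gamma$ is bounded.

\emph{Arcs from $\Gamma$.} From each point of $\Gamma$ follow the arc on which $1/\tau$ moves in the direction $1+i$, until $\arg\tau=-\pi/8$. The function $\varrho$ is constant on each arc. Along $\Gamma$ it decreases strictly from $0.1+o(1)$ to $4hX^2(1+o(1))$. So the arcs are disjoint and cover $\Omega$. On them $\re\tau$ is bounded below, $2\le|\tau|\le2s_1$, and
\[
\Lambda_j(U)\,d\tau=-\frac{1+O(X^{-2})+o(1)}{4h^2}\,d(1/\tau).
\]
For large $X$ the forward propagator is therefore bounded along the arcs as well.

\emph{Closing the estimates.} Follow a part of $\Gamma$ and then an arc. This path has length $O(1/h)$. While $|\mathbf d|\le h^{15}$, equations \eqref{e:slow} give
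\[
\sigma=h\tau+O(h^{14}),\qquad p=p_0(1+O(h^{13})).
\]
Thus $\Lambda(u)=\Lambda(U)+O(h^{10})$ and $\int|N|^2|d\tau|=O(1)$. Gronwall's inequality in \eqref{e:fast} gives $\mathbf d=O(h^{17})$. So the bound on $\mathbf d$ persists, and the solution continues along the whole family of paths.

Finally, the paths with $\varrho\ge0.06$ remain in $\mathcal D$ until $y$ reaches the positive real axis. This proves the last assertion.
\end{proof}

\begin{lemma}\label{l:left}
Let $\tau_X=i/(8hX^2)$ and $\alpha\ne0$. Within $x$-time $O(h^{3/2})$ of $\tau_X$, the solution $\mathcal U_\alpha$ meets $\{I=X\}$ at a point that depends continuously on $(\alpha,\omega)$. There
\[
J=\big(\lambda^{1/2}K(\omega)\alpha,\ 0,\ 0\big)+o(1),
\]
where $K$ is continuous, and $K$ and $1/K$ are bounded.
\end{lemma}

\begin{proof}
Choose the sign of $Y$ so that $Y=X+o(1)$ at $\tau_X$. On the segment from $\tau_X$ to $\tau_X+h^{-1/2}$ we have $I-Y=O(N)$. By \eqref{e:link},
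\[
\frac d{d\tau}\Big(\sigma-\frac i{8I^2}\Big)=h\Big(1-\frac{Y^3}{I^3}\Big)+O(h^{10})=O(h|N|+h^{10}).
\]
At the right end, $\sigma$ and $i/(8I^2)$ both differ from $u$ by an exponentially small amount. Integration gives $I=X+O(h^{3/2})$ at $\tau_X$. Flowing to the section therefore takes time $O(h^{3/2})$, and changes $v,\tilde v$ by a relative $O(h^{1/2})$.

By Lemma \ref{l:far} and \eqref{e:link}, $v_2/v_1=k_-(X)+o(1)$ and $\tilde v_2/\tilde v_1=\tilde k_-(X)+o(1)$. This gives the last two components of $J$. The first comes from the formula for $N$ in Lemma \ref{l:cont}, since $\re\int_0^{\tau_X}\Theta(hs)\,ds=O(1)$.
\end{proof}

\subsection{Real solutions starting at $W=0$}

Let $\beta$ range over a compact subset of $(0,\infty)$, let $|c|\le1$, and put $\kappa=(\beta\lambda^{-1/2}e^{-\pi\lambda/4})^{1/2}$. Let $\mathcal V_{\beta,c}$ be the real solution of \eqref{e:ode} with
\[
W(0)=0,\qquad f(0)=\kappa(1+c),\qquad q(0)=\tfrac12e^{i\pi/4}\sqrt\lambda\,\kappa(1-c).
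\]
After a scaling, its data are those of Lemma \ref{l:lin}, with $\tilde v(0)$ multiplied by $\beta\lambda^{-1/2}$. The following lemma contains the cancellation mechanism.

\begin{lemma}\label{l:right}
The solution $\mathcal V_{\beta,c}$ continues along $0\le x\le X+1$, with $\Pi=O(h^{1/3}e^{-\lambda H})$ and $Y-x=O(h^{1/3})$. It meets $\{I=X\}$ at $x=X+O(h^9)$, where
\[
J=\Big(C_-\beta,\ \frac{C_++C_*\beta\,(3/4)^{i\omega}}{C_-},\ \bar c\Big)+o(1)
\]
for a constant $C_*\ne0$.
\end{lemma}

\begin{proof}
Let $[1-\gamma,1+\gamma]$ lie in the disc of Lemma \ref{l:nf} for $x_0=1$. On $[0,1-\gamma]$, as long as $|Y-x|\le h^{10}$, Lemma \ref{l:lin} and Gronwall's inequality show that $\Pi$ is exponentially small. Hence so is $Y-x$. From there on, $I=x+O(h^9)$ as long as $|\Pi|\le h^{1/4}$. On $[1-\gamma,1+\gamma]$ the vectors $V,\tilde V$ solve the linear system with its matrices perturbed by $O(h^8)$. So $\Pi=O(h^{1/3}e^{-\lambda H})$ there, and the asymptotic formulas of Lemma \ref{l:lin} hold at $1+\gamma$ for $V$ and $\lambda^{1/2}\tilde V/\beta$.

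Divide $[1+\gamma,X+1]$ into finitely many intervals, each inside a disc from Lemma \ref{l:nf}, with $x_*$ interior to an interval in its own disc. On each interval write
\[
V=\sum B_\pm e^{i\lambda S_\pm}E_\pm,\qquad\tilde V=\beta\lambda^{-1/2}\sum\tilde B_\pm e^{i\lambda\tilde S_\pm}\tilde E_\pm.
\]
Initially $(B_-,B_+,\tilde B_-,\tilde B_+)=(C_-,C_+,1,\bar c)+o(1)$. A change of chart alters bounded amplitudes by $O(h^{1/2})$.

In the equations for the amplitudes, the linear terms have bounded coefficients, with phases $\pm\lambda(S_+-S_-)$ or $\pm\lambda(\tilde S_+-\tilde S_-)$. A term of order $j$ in $R$ or $\tilde R$ has a coefficient $O(\lambda^{1-j/2})$. Its phase is $\lambda\psi$ with $\psi'=2jx+l\rho+\tilde l\tilde\rho$ for integers $l,\tilde l$, so $\psi$ is analytic and nonconstant. If no term with $j=1$ is present, Lemma \ref{l:av} shows that the amplitudes vary by $o(1)$.

On the interval containing $x_*$, the equation for $B_+$ has the additional term
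\[
\beta\lambda^{1/2}a(x)e^{i\lambda\varphi(x)}B_-^2\tilde B_-,\qquad\varphi=2S_-+\tilde S_--S_+,\qquad a(x_*)\ne0.
\]
We have $\varphi'=2x-3\rho-\tilde\rho$ and $\varphi''<0$. At $x_*$ we have $(x,\rho,\tilde\rho)=(5,1,7)/\sqrt{24}$, so $\varphi'(x_*)=0$. Integration gives
\[
\varphi=\frac x2\varphi'+\frac12\log\frac{(x+\rho)^3}{x+\tilde\rho},\qquad\varphi(x_*)=\frac12\log\frac34.
\]
Let $Z(x)=\lambda^{1/2}\int^xae^{i\lambda\varphi}$, with the integral starting at the left end of the interval. By van der Corput's lemma $Z$ is uniformly bounded. By stationary phase,
\[
Z=o(1)\quad(x<x_*),\qquad Z=C'(3/4)^{i\omega}+o(1)\quad(x>x_*),\qquad C'\ne0,
\]
locally uniformly away from $x_*$.

Replace $B_+$ by $B_+-\beta ZB_-^2\tilde B_-$. This removes the large term. The new coefficients are the previous bounded oscillating ones times powers of $Z$, so their primitives are $o(1)$. Lemma \ref{l:av} applies again. Thus $B_+$ gains $\beta C'C_-^2(3/4)^{i\omega}+o(1)$, and the other amplitudes change by $o(1)$. We set $C_*=C'C_-^2$.
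\end{proof}

\begin{lemma}\label{l:tri}
The solution $\mathcal V_{\beta,c}$ is holomorphic on the triangle $\Delta=\{0\le\im x\le\re x\le X+1\}$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Since $\re k_-\le\re k_+$ on $\Delta$, there is a smooth family of Hermitian products with
\[
\re\langle A(x)v,v\rangle\ge(\re k_--\eta)\langle v,v\rangle.
\]
Indeed, such products exist locally, also at the Jordan block, and can be patched by a partition of unity. The same holds for $\tilde A$. Along $x=x_0+is$, $0\le s\le x_0$, as long as $|Y-x|\le h^{1/4}$, we obtain
\[
|\Pi(x)|\le C_\eta h^{1/3}\exp\big(-\lambda H(x)+3\lambda\eta s\big).
\]
For $x_0\ge1$ we have $\partial_sH=k_-+\tilde k_->0$ at $s=0$. Together with \eqref{e:H}, the positivity of $H$ on $[0,1)$ and compactness, this gives $H\ge c_0\im x$ on $\Delta$ for some $c_0>0$.

Take $\eta=c_0/6$. Then $\lambda\int|\Pi|\,ds=O(h^{1/3})$, so $Y-x=O(h^{1/3})$ and the assumed bound persists. The solution continues along all these segments.
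\end{proof}

\begin{lemma}\label{l:real}
For real $\xi$, the solution $\mathcal V_{\beta,c}$ exists on a bounded interval $(\xi_-,\xi_+)$, with $W\to\pm W_c$ at its ends. On it $|Q|\le1/10$, $|f|\le Ch^{1/4}$, and $q$ is bounded.
\end{lemma}

\begin{proof}
We use only $W(0)=0$ and $|(f,\sqrt h\,q)(0)|\le Ch^{1/4}e^{-\pi\omega/4}$. By the reflection symmetry it suffices to consider $\xi>0$.

While $W\le\omega^{3/4}$ and $|Q|\le h^{50}$, we have $f''+Wf'=\frac{i\omega}2f$, up to errors $O(h^{50})$ in the coefficients. In the variables $(f,\sqrt h\,q)$, the unit eigenvectors of this system depend only on $W\sqrt h\in[0,\infty]$. They are uniformly transversal and have bounded variation. Hence
\[
|(f,\sqrt h\,q)|\le Ch^{1/4}e^{-\pi\omega/4}\exp\int_0^W\big(\re\sqrt{s^2+2i\omega}-s\big)\,ds.
\]
The integrand is positive and its integral over $(0,\infty)$ is $\pi\omega/4$. The part beyond $\omega^{3/4}$ is $y_0+O(1)$, where $y_0=\sqrt\omega/4$. So the right side is at most $C\kappa_1$, with $\kappa_1=h^{1/4}e^{-y_0}$, and the bound on $Q$ persists.

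Now let $y$ decrease from $y_0$ to $y_c$. Put $s=y_0-y$ and $\nu=-g/y$, so that $|\nu|\le C\omega^{3/4}\kappa_1$ at $s=0$. Assume for the moment that $|Q|\le1/10$ and $\int|Q|\,ds\le1$. Then \eqref{e:ode} gives
\begin{gather*}
4h^2y(y-y_c)(1-2Q)\,\nu_s=-\big(1+O(\sqrt h)\big)\nu+\big(1+O(\sqrt h)\big)f,\\
(1-2Q)|f|_s\le|\nu|,\qquad|Q|\le Cy(|f|^2+|\nu|^2).
\end{gather*}
Let $F(s)$ be the maximum of $|f|$ on $[0,s]$. The damping rate in the first equation exceeds $1/h$, so
\[
|\nu|\le(1+C\sqrt h)F+C\omega^{3/4}\kappa_1e^{-s/h}.
\]
Since $\sqrt h\,y_0=1/4$, Gronwall's inequality gives $F\le C\kappa_1e^s=Ch^{1/4}e^{-y}$. Therefore $\sup|Q|$ and $\int|Q|\,ds$ are $O(h^{1/2})$, and our assumptions persist. As $W'\ge2/5$, the value $W_c$ is reached at a finite $\xi$.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\subsection{Proof of Theorem \ref{t:ode}}

\begin{proof}
We first match the two families. Choose $\beta_0>0$ and $\omega_0\in\mathbb R$ with
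\[
C_++C_*\beta_0(3/4)^{i\omega_0}=0.
\]
Put $\hat\alpha=\lambda^{1/2}K(\omega)\alpha$. Fix $n$, and regard the difference of the values of $J$ for $\mathcal V_{\beta,c}$ and $\mathcal U_\alpha$ as a continuous map of $(\hat\alpha,c,\beta,\omega)\in\mathbb C^2\times\mathbb R^2$ into $\mathbb C^3$. By Lemmas \ref{l:left} and \ref{l:right} it equals
\[
\Big(C_-\beta-\hat\alpha,\ \frac{C_+}{C_-}\Big(1-\frac\beta{\beta_0}(3/4)^{i(\omega-\omega_j)}\Big),\ \bar c\Big)+o(1)
\]
as $j\to\infty$, uniformly on a small ball of fixed radius about $(C_-\beta_0,0,\beta_0,\omega_j)$. The leading term has a nondegenerate zero at the centre of the ball. By Brouwer degree, the difference has a zero in the ball for all large $j$. At this zero, $\mathcal U_\alpha$ and $\mathcal V_{\beta,c}$ are the same orbit up to scaling.

We now show that $\mathcal U_\alpha$ is real at $y=15$. Follow it along the path $\tau=\tau_X(1+is)^{-2}$, $0\le s\le1.1$, which lies in $\Omega$. By Lemma \ref{l:cont} and \eqref{e:link},
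\[
Y=X(1+is)(1+o(1)),\qquad dx/ds=iX(1+o(1)),
\]
and the path starts at $x=X+O(h^{3/2})$. It therefore crosses $\Delta$ and reaches $\arg x=\pi/4$ at $s=1+o(1)$. By Lemma \ref{l:tri}, the state there is that of $\mathcal V_{\beta,c}$ at a positive $\xi$, so it is real.

In the part of $\Omega$ with $|\arg\tau|\le\pi/8$ we have $Q=O(|\tau N|)=o(1)$. Thus $dy/d\tau=1+o(1)$, as well as $y=\tau(1+o(1))$. We can therefore decrease $y$ through real values down to $15$ without leaving $\Omega$, and the state remains real.

By Lemma \ref{l:in}, $\alpha$ is real and the solution is analytic on $0\le y\le15$, including the point $y_c$. Since $N=|f|^2$ on the real solution and $\alpha\ne0$, \eqref{e:cone} gives $\alpha>0$. We recover $\xi$ and $f$ from $W'=\frac12-Q$ and $Wf'=\frac{i\omega}2\ell f$. This continues $\mathcal V_{\beta,c}$ analytically through $\xi_+$, up to $\xi=\infty$. The remaining assertions follow from \eqref{e:cone} and Lemma \ref{l:real}.
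\end{proof}

\subsection{Proof of Theorem \ref{t:st}}

\begin{proof}
Insert a solution from Theorem \ref{t:ode} into \eqref{e:ans}. Then $b>0$, so Lemma \ref{l:red} applies. The dilations are $r\mapsto ar$. Since $|\nabla r|^2=1/b>0$, no symmetry sphere is trapped or marginally trapped.

Where $W>0$, define $z$ and $t$ by
\[
\frac{dz}z=-\frac{d\xi}W=\frac{dy}{y(1-2Q)},\qquad t=-r\sqrt{\eps/(2z)}.
\]
As $Q=O(y)$, we may take $z=h^2y(1+O(y))$, analytic at $y=0$. With $w=2W\sqrt z$ we obtain
\begin{equation}\label{e:polar}
\mathbf g=b\,(-w^2dt^2+dr^2)+r^2d\Omega_n^2.
\end{equation}
Also $\phi$ is a constant of modulus one times $(-t)^{i\omega}\Phi$, where $\Phi=z^{i\omega/2}f$ satisfies $z\Phi_z=-ym\Phi$. The functions $b,w,\Phi$ are analytic in $z=\eps r^2/(2t^2)$ at zero, and $b=w=1$ there. So the solution extends analytically, in Cartesian coordinates, to the centre $\{r=0,\ t<0\}$. The scalar curvature there is $-|\phi_t|^2=-\omega^2\alpha/t^2$.

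Radial null curves satisfy
\begin{equation}\label{e:null}
\frac{d\xi}{d\log r}=2(W_c-W)\ \text{ (ingoing)},\qquad\frac{d\xi}{d\log r}=-2(W_c+W)\ \text{ (outgoing)}.
\end{equation}
Hence $\xi=\xi_+$ is the ingoing cone that ends at the singularity, and $\xi=\xi_-$ is the outgoing cone that starts there. Near $\xi_-$ the derivatives $f'$, $W'$ and $b'=4\eps b\re(q\bar g)$ are bounded; for the last formula see Appendix \ref{a:red}. This gives the Lipschitz extension.

Finally, the number of admissible $j$ is at least $cn^{1/100}$, and different $j$ give different $\omega$.
\end{proof}

\subsection{Proof of Theorem \ref{t:af}}

\begin{proof}
The slice $t=-1$ is a copy of $\mathbb R^{n+1}$, because $z\to\infty$ as $W\to0$. Choose a sphere $r=R$ on it outside the past cone. Cut off $\phi$ and $\phi_t/w$ smoothly beyond $R$. For the new data let $\mathcal E=|\phi_r|^2+|\phi_t/w|^2$. By \eqref{e:red} below, the Hamiltonian constraint is the linear equation
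\[
(1/b)_r=\frac{n-1}r\,(1-1/b)-\frac rn\,\mathcal E/b.
\]
Its solution stays positive, and equals $1-\mathrm{const}\cdot r^{1-n}$ for large $r$. The momentum constraint determines the only nonzero component of the second fundamental form algebraically, and this component vanishes for large $r$. We have obtained smooth data of the required form, unchanged for $r\le R$.

By \eqref{e:null}, the ingoing cone from $r=R$ in $\mathcal M$ reaches $\xi_-$ at a positive radius. Consider the region bounded by the slice, this cone and $\xi=\xi_-$. Again by \eqref{e:null}, past directed radial null curves from its points reach the slice at $r<R$, possibly after passing through the centre. The region therefore lies in the domain of dependence of $\{r\le R\}$, and so it belongs to the development of the new data.
\end{proof}

\section{Closing remarks}

We have not tried to optimize the exponent $100$, and we give no numerical value for the least admissible dimension. Theorem \ref{t:af} is local: it makes no statement about null infinity or about stability. Two questions remain beyond the method. One is the existence of the Hirschmann--Eardley solution in four dimensions. The other is the case of a single real field in high dimensions, where infinitely many harmonics interact.

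\section{Appendix}

\subsection{Proof of Lemma \ref{l:red}}\label{a:red}

\begin{proof}
Locally $-\sqrt{\eps/2}\,(r\,d\xi+2W\,dr)=w\,dt$ for some functions $t$ and $w>0$, and the metric takes the form \eqref{e:polar}. In this gauge \eqref{e:E} reduces to the standard system (compare \cite{EEG1})
\begin{equation}\label{e:red}
\begin{aligned}
\partial_t(\phi_t/w)&=r^{-n}\partial_r(r^nw\phi_r),&\quad rw_r/w&=(n-1)(b-1),\\
\tfrac nr\,\partial_r\log(wb)&=|\phi_r|^2+|\phi_t/w|^2,&\quad\tfrac n{2r}\,\partial_t\log b&=\re(\phi_t\bar\phi_r).
\end{aligned}
\end{equation}
The remaining component follows from the Bianchi identity.

In the coordinates $(r,\xi)$,
\[
w^{-1}\partial_t=-\sqrt{2/\eps}\;r^{-1}\partial_\xi,\qquad\partial_r|_t=\partial_r-2Wr^{-1}\partial_\xi.
\]
Their commutator gives $rw_r/w=1-2W'=2Q$, which is the second equation. Also
\[
\phi_t/w=-\sqrt{2/\eps}\;r^{i\omega-1}q,\qquad\phi_r=2r^{i\omega-1}g,
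\]
so the wave equation is the first equation of \eqref{e:ode}. Using $g'+Wq'=(\frac{i\omega}2-W')q$, we compute
\[
Q'=2\re\big(\bar q\,(q+2\eps Wg)'\big)+4\eps\re\big(\bar g\,(g'+Wq')\big)=2(1-\eps+2\eps Q)\re(q\bar g).
\]
Thus $b'/b=4\eps\re(q\bar g)$, which is the fourth equation. The third reads $Q-Wb'/b=|q|^2+2\eps|g|^2$, which is the definition of $Q$.
\end{proof}

\subsection{Proof of Lemma \ref{l:far}}\label{a:far}

\begin{proof}
For $|u|\ge h$ the terms containing $\eps$ are smaller than the stated errors. Without them,
\begin{gather*}
\dot u=h-2uN\ell\tilde\ell,\qquad\dot N=-(m+\tilde m)N,\qquad\ell=1-2ium,\\
4u^2\dot m=F:=m-\ell^2-(i+6um)\dot u.
\end{gather*}
We look for an invariant graph $m=M(u,N,h)$, $\tilde m=\tilde M(u,N,h)$ as a power series in $(N,h)$. The constant terms are $\ell_0(\pm u)^2$. Since $1+4iu\ell_0=\sqrt{1+8iu}$, the coefficients of $N^jh^l$ are obtained from those of lower total degree by dividing by
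\[
\sqrt{1\pm8iu}+4ju^2\Theta_0(u).
\]
We stop at degree $60$, and choose $u_0$ so that these divisors and $\Theta_0$ stay away from zero. The residual is $O(h^{20})$.

Let $\Theta(u)=(M+\tilde M)(u,0,h)$. On the graph we solve $\dot\sigma=h$ and $\dot p=-\Theta(\sigma)p$ to the same degree, taking for $\sigma-u$ and $\log(p/N)$ polynomials in $(N,h)$ that vanish at $N=0$. The divisors are now $j\Theta_0$ with $j\ge1$. At $h=0$ the function $\dot u$ is divisible by $u$, and hence so is $\sigma-u$. This proves \eqref{e:slow} and the estimates for $\sigma$ and $p$.

Let $\mathbf d_0=(m-M,\tilde m-\tilde M)$. On the graph,
\[
F_m=\sqrt{1+8iu}+O(|u|h+|u|^2|N|),\qquad F_{\tilde m}=O(|u|^2|N|).
\]
The derivatives of $\dot u$ and $\dot N$ with respect to $m,\tilde m$ are $O(N)$. So $\mathbf d_0$ satisfies \eqref{e:fast} with $\Lambda$ replaced by $\Lambda+NB(u)$, for a holomorphic matrix $B$.

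Solve $\Theta_0S+[\Lambda,S]=-B$. The difference $\Lambda_1-\Lambda_2$ has a pole at zero. After decreasing $u_0$, the matrices $S$, $S_u$ and $[\Lambda,S]$ are therefore holomorphic and bounded. The substitution $\mathbf d_0=(\mathrm{Id}+NS)\mathbf d$ removes $NB$ at the cost of $O(|N|^2+h|N|)$.
\end{proof}

\subsection{Proof of Lemma \ref{l:nf}}\label{a:nf}

\begin{proof}
Divide \eqref{e:v} by $i\lambda$ and order terms by their total degree in $(\Pi,h)$. The equation for $Y$ then has degree one, so differentiating a coefficient in $Y$ raises the degree. We apply the Poincar\'e--Dulac procedure up to degree $40$. It preserves the scaling symmetry and leaves a remainder $O(\lambda h^{10})$.

For $x\ge1$ the four numbers $\theta_{ab}=k_a+\tilde k_b$ are positive, since $\rho+\tilde\rho<2x$. On scalar terms of degree $j\ge1$ in $\Pi$, the eigenvalues of the homological operator are sums $\Sigma_j$ of $j$ of these numbers. All such terms can therefore be removed from the equation for $Y$, in a unique way. This defines $I$.

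On the terms of order $j$ in the equations for $v$ and $\tilde v$, the eigenvalues are
\[
\Sigma_j+k_a-k_b\qquad\text{and}\qquad\Sigma_j+\tilde k_a-\tilde k_b.
\]
At $x_0=1$ they lie in $2j+\sqrt2\,\mathbb Z$ and are nonzero. The operators are then invertible near $x_0$, although $A(1)$ is not diagonalizable, and all terms can be removed. For $x_0>1$ we use eigencoordinates, and keep only the monomials whose eigenvalue vanishes at $x_0$.

For $j=1$ this requires $\theta_{ab}=2\rho$ or $\theta_{ab}=2\tilde\rho$. The second case is impossible, because
\[
\theta_{a+}>2\tilde\rho>2x+\rho-\tilde\rho\ge\theta_{a-}.
\]
In the first case only $\theta_{--}$ is possible, as the other three exceed $2\rho$. The equation $2x-3\rho-\tilde\rho=0$ has the single root $x_*$.

It remains to compute the coefficient. For $v=V_-(1,k_-)$ and $\tilde v=\tilde V_-(1,\tilde k_-)$, to lowest order
\[
Y-I=\frac{k_-\tilde k_-}{2\theta_{--}}V_-\tilde V_-,\qquad(A(Y)-A(I))v=(Y-I)\,\frac{k_-V_-}\rho\big((1,k_+)-(1,k_-)\big).
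\]
So the coefficient is $k_-^2\tilde k_-/(2\rho\,\theta_{--})$, which is nonzero. Removing the other cubic monomials does not change it.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} V. I. Arnold, \emph{Geometrical Methods in the Theory of Ordinary Differential Equations}, Springer, 1988.
\bibitem{CW} M. J. Capi\'nski, A. Wasieczko, Geometric proof of strong stable/unstable manifolds, with application to the restricted three body problem, arXiv:1401.3015.
\bibitem{CTW} S. J. Chapman, P. H. Trinh, T. P. Witelski, Exponential asymptotics for thin film rupture, \emph{SIAM J. Appl. Math.} 73 (2013).
\bibitem{Ch} M. W. Choptuik, Universality and scaling in gravitational collapse of a massless scalar field, \emph{Phys. Rev. Lett.} 70 (1993).
\bibitem{C94} D. Christodoulou, Examples of naked singularity formation in the gravitational collapse of a scalar field, \emph{Ann. of Math.} 140 (1994).
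\bibitem{C99} D. Christodoulou, The instability of naked singularities in the gravitational collapse of a scalar field, \emph{Ann. of Math.} 149 (1999).
\bibitem{EEG1} C. Ecker, F. Ecker, D. Grumiller, Analytic discrete self-similar solutions of Einstein--Klein--Gordon at large $D$, arXiv:2601.14358.
\bibitem{EEG2} C. Ecker, F. Ecker, D. Grumiller, Critical collapse remains discretely self-similar at large $D$, arXiv:2611.07007.
\bibitem{EH} R. Emparan, C. P. Herzog, Large $D$ limit of Einstein's equations, \emph{Rev. Mod. Phys.} 92 (2020).
\bibitem{GHJ} Y. Guo, M. Had\v{z}i\'c, J. Jang, Naked singularities in the Einstein--Euler system, \emph{Ann. PDE} 9 (2023).
\bibitem{HE} E. W. Hirschmann, D. M. Eardley, Universal scaling and echoing in the gravitational collapse of a complex scalar field, \emph{Phys. Rev. D} 51 (1995).
\bibitem{IKSY} K. Iwasaki, H. Kimura, S. Shimomura, M. Yoshida, \emph{From Gauss to Painlev\'e}, Vieweg, 1991.
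\bibitem{KS} M. D. Kruskal, H. Segur, Asymptotics beyond all orders in a model of crystal growth, \emph{Stud. Appl. Math.} 85 (1991).
\bibitem{RT} M. Reiterer, E. Trubowitz, Choptuik's critical spacetime exists, \emph{Comm. Math. Phys.} 368 (2019).
\bibitem{SO} E. Sorkin, Y. Oren, Choptuik's scaling in higher dimensions, \emph{Phys. Rev. D} 71 (2005).
\bibitem{W} W. Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.
\bibitem{Z} W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results, arXiv:2605.16235.
\end{thebibliography}

\end{document}
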